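# Lattice minimizing movements in every dimension: convergence to a quantized curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the Almgren–Taylor–Wang scheme is run on a lattice with time step proportional to the lattice spacing, its limit is not the mean curvature flow: interfaces are pinned and velocities are quantized. This limit has been identified only for particular planar models. We identify it in every dimension, for arbitrary bounded initial sets and through singularities. The energies we treat include all translation-invariant ferromagnetic pair interactions with finite first moment, and the Blume–Emery–Griffiths model with evaporating surfactant. The limit velocity is an explicit discontinuous function of the anisotropic mean curvature. We prove that this law has a unique level-set flow when the surface tension is an arbitrary norm. The same proof gives well-posedness of nonlinear curvature flows for anisotropies that are neither smooth nor crystalline.

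## 1. Introduction

### 1.1 The scheme

Fix $d\ge2$ and a norm $\sigma$ on $\mathbb R^d$, with dual norm $\sigma^\circ$. Let $\varepsilon\to0$ along a sequence and put $\mathbb Z_\varepsilon=\varepsilon\mathbb Z^d$. The time step satisfies $\tau\to0$ and $\tau/\varepsilon\to\zeta\in(0,\infty]$. The regime $\zeta<\infty$ is called *critical*. A *cube* is a set $[-R,R]^d$.

The energies are functions $P_\varepsilon\ge0$ on finite subsets of $\mathbb Z_\varepsilon$, with $P_\varepsilon(\emptyset)=0$. For $v\ge0$ with bounded support put
$$\hat P_\varepsilon(v)=\int_0^\infty P_\varepsilon(\{v>s\}\cap\mathbb Z_\varepsilon)\,ds .$$
We assume:

* **(P1)** $P_\varepsilon$ is translation invariant and submodular: $P_\varepsilon(E\cup F)+P_\varepsilon(E\cap F)\le P_\varepsilon(E)+P_\varepsilon(F)$.
* **(P2)** $P_\varepsilon(E\cap Q)\le P_\varepsilon(E)$ for every cube $Q$.
* **(P3)** If $0\le v_\varepsilon\to v$ in $C_c^\infty(\mathbb R^d)$, then $\hat P_\varepsilon(v_\varepsilon)\to\int\sigma(\nabla v)$.

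**Example 1 (Ising energies).** Let $a_j\ge0$, $j\in\mathbb Z^d$, satisfy $\sum a_j|j|<\infty$, with $\{j:a_j>0\}$ spanning $\mathbb R^d$. Put
$$P_\varepsilon(E)=\varepsilon^{d-1}\sum_j a_j\,\#\{x\in E:x+\varepsilon j\notin E\},\qquad \sigma(p)=\tfrac12\sum_j a_j|j\cdot p| .$$
Each term is submodular. It counts the runs of $E$ along progressions of step $\varepsilon j$, which gives (P2). Property (P3) follows from Riemann sums and dominated convergence.

**Example 2 (any norm).** Given $\sigma$, let $r=\sqrt\varepsilon$, $B=\{\sigma^\circ\le r\}\cap\mathbb Z_\varepsilon$, and $P_\varepsilon(E)=r^{-1}\varepsilon^d(\#(E+B)-\#E)$. Property (P1) is clear. Property (P3) follows from $\hat P_\varepsilon(v)=r^{-1}\varepsilon^d\sum_x(\max_{x+B}v-v(x))$. For (P2), let $H=\{x\cdot e\le R\}$ and let $y$ maximize $y\cdot e$ on $B$. Then $(E\setminus H)+y$ is disjoint from $(E\cap H)+B$, so $P_\varepsilon(E\cap H)\le P_\varepsilon(E)$.

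The dissipation is built from a continuous even function $c:\mathbb R^d\to[0,\infty)$ that vanishes only at $0$ and tends to infinity at infinity. The usual choice is a norm. The *depth* of a site $x$ in $F\subset\mathbb Z_\varepsilon$ is
$$\operatorname{dep}_F(x)=\begin{cases}\ \ \min_{y\in\mathbb Z_\varepsilon\setminus F}c\big(\frac{y-x}\tau\big),&x\in F,\\ -\min_{y\in F}c\big(\frac{y-x}\tau\big),&x\notin F,\end{cases}$$
with $\min\emptyset=\infty$. A *discrete flow* is any sequence of finite sets with
$$E^\varepsilon_n\in\operatorname*{argmin}_E\Big\{P_\varepsilon(E)+\varepsilon^d\sum_{x\in E\triangle E^\varepsilon_{n-1}}|\operatorname{dep}_{E^\varepsilon_{n-1}}(x)|\Big\}.\tag{1}$$
By (P2), minimizers exist and lie in every cube containing $E_0^\varepsilon$. When $c$ is a norm, (1) is the lattice version of the scheme of [ATW, LS] introduced in [BGN].

### 1.2 Previous results

Braides, Gelli and Novaga [BGN] treated nearest-neighbour interactions on $\mathbb Z^2$, for rectangles, polyrectangles and some more general sets. In the critical regime they found pinning, quantized velocities and non-uniqueness. Other planar models were then analysed one at a time; see [BSc, S] and the book [BS].

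Cicalese, Fusco and Savaré [CFS1, CFS2] treated the planar Blume–Emery–Griffiths (BEG) model when the initial set is an octagon. These works rely on an explicit description of the minimizers. To my knowledge, the critical limit of (1) has not been identified for general data in any dimension $d\ge3$.

Chambolle, De Gennaro and Morini [CDM] proved convergence in all dimensions for a different scheme, whose distance function is modified so as to remove pinning and drift.

The continuum theory did not cover the expected limit either. Level-set well-posedness was known for:

* continuous nonlinear laws with smooth $\sigma$ [CGG, G];
* continuous nonlinear laws with purely crystalline $\sigma$ [GP], and with piecewise smooth $\sigma$ in the plane [GG];
* laws affine in the curvature with arbitrary $\sigma$ [CMNP].

See [ADMS] for a recent account.

### 1.3 New results

Let $\Lambda=\zeta^{-1}\mathbb Z^d$ if $\zeta<\infty$, and $\Lambda=\mathbb R^d$ if $\zeta=\infty$. The limit law is
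$$V=-G(\nu,\kappa_\sigma),\qquad G(p,\kappa)=\operatorname{sgn}(\kappa)\,\max\{p\cdot\xi:\ \xi\in\Lambda,\ c(\xi)\le|\kappa|\}.\tag{2}$$
Here $\nu$ is the outer normal, $V$ the normal velocity and $\kappa_\sigma$ the $\sigma$-mean curvature. Level-set solutions are defined in Section 2.

**Theorem A (well-posedness).** *For every $\sigma$, $c$, $\zeta$ and every $0\le u_0\in C_c(\mathbb R^d)$, the law (2) has a unique level-set solution $u$ with $u(\cdot,0)=u_0$.*

We say that lattice sets *converge to a set $U$ away from a closed set $\Gamma$* if, on each compact set disjoint from $\Gamma$, they have the same lattice points as $U$ for all small $\varepsilon$.

**Theorem B (convergence).** *Assume (P1)–(P3) and let $s>0$. Let the sets $E_0^\varepsilon$ lie in a fixed cube and converge to $\{u_0>s\}$ away from $\{u_0=s\}$. Then, for every choice of minimizers in (1), the sets $\{(x,t):x\in E^\varepsilon_{\lfloor t/\tau\rfloor}\}$ converge to $\{u>s\}$ away from $\{u=s\}$.*

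One may take $E_0^\varepsilon=\{u_0\ge s\}\cap\mathbb Z_\varepsilon$, and every compact set has the form $\{u_0\ge s\}$. For all but countably many $s$, the set $\{u=s\}$ is Lebesgue null, so the whole sequence converges in $L^1_{\rm loc}$ to a unique limit. Thus the non-uniqueness found in [BGN] is confined to countably many levels.

For the BEG model, a *configuration* is a map $\omega:\mathbb Z_\varepsilon\to\{-1,0,1\}$ equal to $-1$ outside a finite set. Put $I(\omega)=\{\omega=1\}$, $N(\omega)=\#\{\omega=0\}$, and
$$\mathcal H(\omega)=\sum_{\{x,y\}:|x-y|=\varepsilon}\big(1-\omega_x\omega_y-k(1-\omega_x^2\omega_y^2)\big).$$

**Theorem C (BEG model).** *Let $\frac{d-1}{d+1}<k<1$ and $0\le\mu_\varepsilon\to0$. Let $\omega_n$ minimize*
$$\varepsilon^{d-1}\big(\mathcal H(\omega)+\mu_\varepsilon|N(\omega)-N(\omega_{n-1})|\big)+\varepsilon^d\sum_{I(\omega)\triangle I(\omega_{n-1})}|\operatorname{dep}_{I(\omega_{n-1})}| .$$
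*Then Theorem B holds for $E_n^\varepsilon=I(\omega_n)$, with $\sigma(p)=(1-k)(\|p\|_1+d\|p\|_\infty)$. Nothing is assumed about the initial surfactant $\{\omega_0=0\}$.*

The scheme of [CFS1] is the case $d=2$, $c=\|\cdot\|_1$, $\mu_\varepsilon=\varepsilon^{\gamma-2}/\zeta$. So Theorem C settles their evaporating regime $\gamma>2$ for all shapes and dimensions. We do not treat $\gamma\le2$, nor periodic or random media.

If $c$ is the $\ell^1$ or $\ell^\infty$ norm, with dual norm $c^\circ$, then $G(p,\kappa)=c^\circ(p)\lfloor\zeta\kappa\rfloor/\zeta$ for $\kappa\ge0$. For a side of length $L$, the value $\kappa=2/L$ gives the law of [BGN]. The values $2(1-k)/L$ and $2\sqrt2(1-k)/L$ give the two laws of [CFS1] for $\gamma>2$. For other norms, such as the Euclidean one, $G$ need not factor into a mobility times a function of the curvature.

With $\zeta=\infty$ and $c=g^{-1}\circ\psi^\circ$, Theorem A gives well-posedness of $V=-\psi(\nu)g(\kappa_\sigma)$. Here $\psi,\sigma$ are arbitrary norms and $g$ is any odd increasing homeomorphism of $\mathbb R$.

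**Method and credits.** We never describe a minimizer. We slide a fixed profile against the evolving set, and read the curvature from the profile and the normal from the translation variable. This separation removes the need for any structure on $\sigma$. The jumps of $G$ are handled by a dilation whose direction is selected by the sign of the velocity.

Resolvents as test functions, and shift parameters in the comparison proof, come from [GG, GGP, GP]. Relaxed limits come from [BaS], the level-by-level construction of the resolvent from [C], and the use of $\hat P_\varepsilon$ from [CGL].

## 2. Subflows

In Sections 2 and 4 we use only the following properties of $G$, all immediate from (2).

**(G)** $G$ is continuous, even and positively one-homogeneous in $p$. It is odd and nondecreasing in $\kappa$. For $p\ne0$, it tends to $0$ as $\kappa\to0$ and to $\infty$ as $\kappa\to\infty$.

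**Definition 2.1.** Let $D$ be bounded and open. A Lipschitz function $\phi$ on $\mathbb R^d$ has *curvature $>\kappa$ in $D$* if, for some $\kappa'>\kappa$,
$$\int_D\sigma(\nabla\phi-\nabla w)\ge\int_D\sigma(\nabla\phi)+\kappa'\int_Dw\tag{3}$$
for all Lipschitz $w\ge0$ with compact support in $D$.

Inequality (3) holds if there is a Cahn–Hoffman field $z\in\partial\sigma(\nabla\phi)$ with $\operatorname{div}z\ge\kappa'$. It is the usual weak lower bound on the curvature of the sublevel sets of $\phi$.

For a closed set $E\subset\mathbb R^d\times[0,\infty)$, with time slices $E(t)$, define on $\mathbb R^d\times\mathbb R$
$$m(y,t)=\max\{\phi(x):x\in\overline D,\ (x+y,t)\in E\},\qquad\max\emptyset=-\infty .$$

**Definition 2.2.** A *test* for $E$ at $(y_0,t_0)$ consists of a function $\phi$ with curvature $>\kappa$ in $D$ and a $C^1$ function $\vartheta$, such that:

* $m(y_0,t_0)$ is finite and is not attained at any $x\in\partial D$;
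* $m-\vartheta$ has a local maximum at $(y_0,t_0)$.

The set $E$ is a *subflow* if every test with $t_0>0$ satisfies
$$\partial_t\vartheta+G(\nabla\vartheta,\kappa)\le0\quad\text{at }(y_0,t_0).\tag{4}$$
A *level-set solution* is a continuous $u\ge0$ on $\mathbb R^d\times[0,\infty)$, vanishing for $x$ outside some cube, such that $\{u\ge s\}$ and $\{u\le s\}$ are subflows for all $s>0$.

Proposition 6.1 compares this with the established notions.

**Lemma 2.3 (no nucleation).** *Suppose that a closed set $E$ contains $(x_0,t_0)$ and misses $B_\rho(x_0)\times(t_0-\rho,t_0)$. Then some test at $(0,t_0)$, with $\overline D\subset B_\rho(x_0)$, violates (4).*

*Proof.* For small $r$ take $D=\{\sigma^\circ(x-x_0)<2r\}$, $\phi=-\max\{\sigma^\circ(x-x_0),r\}$ and $\vartheta=t$. The Lipschitz field $z=(x-x_0)/\phi$ lies in $\partial\sigma(\nabla\phi)$, so (3) holds for some $\kappa'$.

We have $m\le-r=m(0,t_0)$, and $\phi=-2r$ on $\partial D$. Near $(0,t_0)$ we have $m=-\infty$ for $t<t_0$. So this is a test, and the left side of (4) equals $1$. ∎

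**Lemma 2.4.** *The intersection $E$ of a decreasing sequence of subflows $E_j$ is a subflow.*

*Proof.* Take a test for $E$. After adding a quadratic to $\vartheta$, the maximum is strict on a compact neighbourhood $\mathcal N$ of $(y_0,t_0)$. Maximize $\phi(x)-\vartheta(y,t)$ over $x\in\overline D$ and $(y,t)\in\mathcal N$ with $(x+y,t)\in E_j$.

Cluster points of maximizers solve the same problem for $E$. Hence, for large $j$, we obtain tests for $E_j$ at points converging to $(y_0,t_0)$. Pass to the limit in (4), with $\kappa$ fixed. ∎

## 3. The resolvent and its lattice approximation

Let $\mathcal L$ be the set of nonnegative Lipschitz functions on $\mathbb R^d$ with compact support.

**Lemma 3.1.** *Let $f\in\mathcal L$ and $\lambda>0$. The functional*
$$\mathcal R(v)=\int\sigma(\nabla v)+\frac1{2\lambda}\int(v-f)^2$$
*has a unique minimizer $v=R_\lambda f$ in $\mathcal L$, and $R_\lambda f\to f$ uniformly as $\lambda\to0$.*

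*Under (P1)–(P3), there are finitely supported $v_\varepsilon:\mathbb Z_\varepsilon\to[0,\infty)$ converging uniformly to $v$ with the following property. Put $h_\varepsilon=(f-v_\varepsilon)/\lambda$. For finite $E$ and $s>0$,*
$$P_\varepsilon(E)-P_\varepsilon(E\setminus A)\ge\varepsilon^d\sum_Ah_\varepsilon\quad\text{if }E\subset\{v_\varepsilon\ge s\},\ A=E\cap\{v_\varepsilon=s\},\tag{5}$$
$$P_\varepsilon(E\cup A)-P_\varepsilon(E)\le\varepsilon^d\sum_Ah_\varepsilon\quad\text{if }E\supset\{v_\varepsilon>s\},\ A=\{v_\varepsilon=s\}\setminus E.\tag{6}$$

*Proof.* By Example 2 we may assume that energies $P_\varepsilon$ are given. Let $f$ be $L$-Lipschitz and supported in a cube $Q$. For $s>0$, (P2) provides a minimizer $S_s\subset Q$ of
$$F_s(S)=P_\varepsilon(S)+\frac{\varepsilon^d}\lambda\sum_S(s-f)$$
among all finite sets. It is empty for $s>\max f$.

Let $y\in\mathbb Z_\varepsilon$, $s-s'>L|y|$ and $S=S_s+y$. Compare $S$ with $S\cap S_{s'}$ in the translated problem, and compare $S_{s'}$ with $S\cup S_{s'}$. Adding the two inequalities and using (P1) gives
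$$\sum_{x\in S\setminus S_{s'}}\big(s-s'+f(x)-f(x-y)\big)\le0 .$$
Every term is positive, so $S_s+y\subset S_{s'}$.

It follows that $v_\varepsilon(x)=\sup(\{0\}\cup\{s:x\in S_s\})$ is $L$-Lipschitz, and that $S_s=\{v_\varepsilon>s\}$ for all but finitely many $s$. Taking one-sided limits in $s$, both $\{v_\varepsilon>s\}$ and $\{v_\varepsilon\ge s\}$ minimize $F_s$ for every $s>0$.

With $S=\{v_\varepsilon>s\}$, submodularity and minimality give
$$P_\varepsilon(E)-P_\varepsilon(E\setminus A)\ge P_\varepsilon(S\cup A)-P_\varepsilon(S)\ge\varepsilon^d\sum_Ah_\varepsilon ,$$
which is (5). With $S=\{v_\varepsilon\ge s\}$ they give
$$P_\varepsilon(E\cup A)-P_\varepsilon(E)\le P_\varepsilon(S)-P_\varepsilon(S\setminus A)\le\varepsilon^d\sum_Ah_\varepsilon ,$$
which is (6).

Integrating in $s$ shows that $v_\varepsilon$ minimizes $\hat P_\varepsilon(w)+\frac{\varepsilon^d}{2\lambda}\sum(w-f)^2$ among finitely supported $w\ge0$. Along a subsequence, $v_\varepsilon$ converges uniformly to an $L$-Lipschitz $v\in\mathcal L$.

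For a mollifier $\varrho\ge0$, the functions $w_\varepsilon=\varepsilon^d\sum_y\varrho(\cdot-y)v_\varepsilon(y)$ converge to $\varrho*v$ in $C_c^\infty$. On the lattice they are nonnegative combinations of translates of $v_\varepsilon$, with total weight $1+o(1)$. By Lovász's theorem [L], submodularity makes the one-homogeneous functional $\hat P_\varepsilon$ convex. So (P3) gives
$$\int\sigma(\nabla(\varrho*v))\le\liminf\hat P_\varepsilon(v_\varepsilon).$$
Letting $\varrho$ concentrate and using (P3) again, we get $\mathcal R(v)\le\mathcal R(w)$ for smooth $w\in\mathcal L$. By mollification this holds for all $w\in\mathcal L$.

Strict convexity gives uniqueness, and hence convergence of the whole sequence. Finally, $\|v-f\|_2^2\le2\lambda\int\sigma(\nabla f)$. Together with the Lipschitz bound, this gives $R_\lambda f\to f$ uniformly. ∎

We will use the Euler–Lagrange inequality in the following form. For a constant $C$ and either sign, put
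$$\psi=\pm(R_\lambda f-C),\qquad\psi_0=\pm(f-C),\qquad H=(\psi-\psi_0)/\lambda .$$
Let $D\subset\{R_\lambda f>0\}$ be open, and let $w$ be Lipschitz with compact support in $D$, of any sign. Compare $v$ with $v\mp tw$, use that $\sigma$ is convex and even, and let $t\downarrow0$. This gives
$$\int_D\sigma(\nabla\psi-\nabla w)\ge\int_D\sigma(\nabla\psi)+\int_DHw.\tag{7}$$
Note that $H$ is continuous.

## 4. The avoidance principle

**Theorem 4.1.** *Let $\sigma$ be any norm and let $G$ satisfy (G). Let $E,F$ be subflows, one of which lies in $Q\times[0,\infty)$ for some cube $Q$. If $E(0)\cap F(0)=\emptyset$, then $E\cap F=\emptyset$.*

*Proof.* Suppose that $E\cap F\ne\emptyset$.

**Step 1: a generic contact.** For $\alpha\ge1$ and $\pi=(\pi_0,\pi_1,\pi_2)\in\mathbb R^d\times(0,\infty)^2$, put $S(t,s)=(t-s)^2+\pi_1t+\pi_2s$ and
$$\ell_\alpha(\pi)=\min\{|y-\alpha x-\pi_0|^2+S(t,s):\ (x,t)\in E,\ (y,s)\in F\}.$$
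Minimizers exist, and they stay bounded when $(\alpha,\pi)$ stays in a compact set. To a minimizer we attach
$$p=2(y-\alpha x-\pi_0),\qquad a=\partial_tS,\qquad b=\partial_sS .$$
Then $a+b=\pi_1+\pi_2>0$.

The function $\ell_\alpha(\pi)-|\pi_0|^2$ is a minimum of affine functions of $\pi$. So $\ell_\alpha$ is locally Lipschitz and differentiable almost everywhere. Call $\pi$ *regular* if it is a point of differentiability. At a regular $\pi$, every minimizer satisfies $(-p,t,s)=\nabla\ell_\alpha(\pi)$. In particular, all minimizers have the same $p,t,s,a,b$.

Since $E\cap F\ne\emptyset$, we have $\ell_1(\pi)\to0$ as $\pi\to0$. Hence, for $\alpha=1$ and small $\pi$, all minimizers have $t,s>0$. Otherwise they would cluster at a point of $E(0)\cap F(0)$.

Fix such a regular $\pi^*$. One of $a,b$ is positive, and after exchanging $E$ and $F$ if necessary, $b>0$. By compactness, there are $\alpha>1$ and an open ball $\Pi\ni\pi^*$ such that, for $\pi\in\Pi$, all minimizers for $\ell_\alpha(\pi)$ have $t,s,b>0$. Fix this $\alpha$.

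We claim that some regular $\pi\in\Pi$ has $p\ne0$. If not, $\ell_\alpha$ does not depend on $\pi_0$ in $\Pi$. Take a minimizer $(\hat x,\hat t,\hat y,\hat s)$ at a regular $\pi\in\Pi$. For $(y,s)\in F$ with $y$ near $\hat y$, use $(\hat x,\hat t,y,s)$ as a competitor, with $\pi_0$ replaced by $y-\alpha\hat x$. This gives
$$0\le S(\hat t,s)-S(\hat t,\hat s)=b(s-\hat s)+(s-\hat s)^2 .$$
So $s\notin(\hat s-b,\hat s)$, which contradicts Lemma 2.3 for $F$. This proves the claim.

Fix a regular $\pi\in\Pi$ with $p\ne0$, and let $\hat t,\hat s>0$ be its contact times.

**Step 2: using the dilation.** By (G), the number $\kappa_0=\inf\{\kappa:G(p,\kappa)\ge b\}$ lies in $(0,\infty)$. Choose
$$\kappa_0/\alpha<\kappa_1<\kappa<\kappa_2<\kappa_0 .$$
Then
$$a+G(\alpha p,\alpha\kappa_1)\ge a+\alpha b>0,\qquad b+G(p,-\kappa_2)>0.\tag{8}$$
If $\phi$ has curvature $>\kappa_*$ in $D$, then $\phi(\alpha\,\cdot)$ has curvature $>\alpha\kappa_*$ in $D/\alpha$. Therefore $\tilde E=\{(\alpha x+\pi_0,t):(x,t)\in E\}$ is a subflow for the law $G(\alpha\,\cdot,\alpha\,\cdot)$.

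**Step 3: separating the variables.** Put
$$g_1(t)=a(t-\hat t)+2(t-\hat t)^2-\tfrac18|p|^2,\qquad g_2(s)=b(s-\hat s)+2(s-\hat s)^2-\tfrac18|p|^2 .$$
Define the locally Lipschitz functions
$$U_1(z)=\min_{(x,t)\in\tilde E}\big[2|x-z|^2+g_1(t)\big],\qquad U_2(z)=\min_{(y,s)\in F}\big[2|y-z|^2+g_2(s)\big].$$
For $(x,t)\in\tilde E$ and $(y,s)\in F$,
$$2|x-z|^2+2|y-z|^2+g_1(t)+g_2(s)\ \ge\ |y-x|^2+S(t,s)-\ell_\alpha(\pi)\ \ge\ 0 .$$
Equality holds throughout exactly when the two points come from a minimizer and $z=(x+y)/2$.

So $U_1+U_2\ge0$, and $M=\{U_1+U_2=0\}$ is nonempty and compact. Regularity of $\pi$ and compactness give the following.

$(*)$ If $\operatorname{dist}(z_j,M)\to0$ and $(x_j,t_j)$ realizes $U_1(z_j)$, then $(x_j-z_j,t_j)\to(-p/4,\hat t)$. For $U_2$ the corresponding limit is $(p/4,\hat s)$.

**Step 4: a common test function.** Let $O\supset M$ be an open ball and put $\psi_0=(U_1-U_2)/2$. Choose a constant $C$ and $f\in\mathcal L$ with $f=C+\psi_0\ge1$ on $\overline O$. Let $\psi=R_\lambda f-C$ and $H=(\psi-\psi_0)/\lambda$ on $\overline O$.

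For small $\lambda$, (7) holds in $O$. Also $\lambda H\to0$ uniformly on $\overline O$, and
$$\psi-U_1=\lambda H-\tfrac12(U_1+U_2),\qquad-\psi-U_2=-\lambda H-\tfrac12(U_1+U_2).$$
Fix $z_0\in M$. Along a sequence $\lambda\to0$, either always $H(z_0)\ge\kappa$ or always $H(z_0)\le\kappa$.

Suppose first that $H(z_0)\ge\kappa$. Let $C_\lambda=\max_{\overline O}(\psi-U_1)$, and let $M_\lambda$ be the set of maximum points. For $z\in M_\lambda$, comparison with $z_0$ gives
$$\lambda H(z)-\lambda H(z_0)\ge\tfrac12(U_1+U_2)(z)\ge0 .$$
Thus $H\ge\kappa$ on $M_\lambda$, and $M_\lambda$ approaches $M$ as $\lambda\to0$. For small $\lambda$, the open set $D=\{z\in O:H>(\kappa_1+\kappa)/2\}$ therefore contains $M_\lambda$. By (7), $\psi$ has curvature $>\kappa_1$ in $D$.

If $z\in\overline D$ and $(z+y,t)\in\tilde E$, then
$$\psi(z)\le U_1(z)+C_\lambda\le2|y|^2+g_1(t)+C_\lambda=:\vartheta(y,t).$$
Equality throughout forces $z\in M_\lambda\subset D$. It does hold when $z_\lambda\in M_\lambda$ and $(z_\lambda+y_\lambda,t_\lambda)$ realizes $U_1(z_\lambda)$.

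So we have a test for $\tilde E$ at $(y_\lambda,t_\lambda)$. By $(*)$, $(4y_\lambda,t_\lambda)\to(-p,\hat t)$, and hence $t_\lambda>0$ for small $\lambda$. Therefore
$$g_1'(t_\lambda)+G(4\alpha y_\lambda,\alpha\kappa_1)\le0 .$$
In the limit, $a+G(\alpha p,\alpha\kappa_1)\le0$. This contradicts (8).

If $H(z_0)\le\kappa$, repeat the argument with $(F,U_2,g_2,-\psi,-H,-\kappa,-\kappa_2)$ in place of $(\tilde E,U_1,g_1,\psi,H,\kappa,\kappa_1)$. It gives $b+G(p,-\kappa_2)\le0$, which again contradicts (8). ∎

## 5. Limits of discrete flows are subflows

We isolate the one consequence of minimality that we need, so that it can be reused for the BEG model.

**Definition 5.1.** A family $(E_n^\varepsilon)$ has the *contact property* if the following holds for every $f\in\mathcal L$ and $\lambda>0$, with $v=R_\lambda f$ and $h=(f-v)/\lambda$. There are finitely supported $w^\pm_\varepsilon:\mathbb Z_\varepsilon\to[0,\infty)$ converging uniformly to $v$, and numbers $o_\varepsilon\to0$, such that for all $n\ge1$ and $y\in\mathbb Z_\varepsilon$:

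* **(C1)** If $E_n^\varepsilon\ne\emptyset$ and the minimum of $w^+_\varepsilon$ on $E^\varepsilon_n-y$ is positive, then some minimum point $x$ has $\operatorname{dep}_{E^\varepsilon_{n-1}}(x+y)\ge h(x)-o_\varepsilon$.
* **(C2)** If the maximum of $w^-_\varepsilon$ on $\mathbb Z_\varepsilon\setminus(E^\varepsilon_n-y)$ is positive, then some maximum point $x$ has $\operatorname{dep}_{E^\varepsilon_{n-1}}(x+y)\le h(x)+o_\varepsilon$.

**Lemma 5.2.** *Discrete flows (1) have the contact property.*

*Proof.* Take $w^\pm_\varepsilon=v_\varepsilon$ from Lemma 3.1. By translating the flow, assume $y=0$. The case $E^\varepsilon_{n-1}=\emptyset$ is trivial. Otherwise the functional in (1) equals $P_\varepsilon(E)-\varepsilon^d\sum_E\operatorname{dep}_{E^\varepsilon_{n-1}}$ plus a constant.

Let $A$ be the set of minimum points in (C1). Comparing $E_n^\varepsilon$ with $E_n^\varepsilon\setminus A$ and using (5) gives $\sum_A\operatorname{dep}_{E^\varepsilon_{n-1}}\ge\sum_Ah_\varepsilon$. Since $h_\varepsilon\to h$ uniformly, (C1) follows.

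For (C2), let $A$ be the set of maximum points, compare with $E_n^\varepsilon\cup A$, and use (6). ∎

**Proposition 5.3.** *Let the sets $E_n^\varepsilon$ lie in a fixed cube and have the contact property. Let $X_n^\varepsilon$ denote either these sets or their complements in $\mathbb Z_\varepsilon$. Let $X$ be the set of cluster points of sequences $(x_\varepsilon,n_\varepsilon\tau)$ with $x_\varepsilon\in X^\varepsilon_{n_\varepsilon}$. Let $X^0$ be the set of cluster points of sequences $x_\varepsilon\in X_0^\varepsilon$. Then $X$ is a subflow and $X(0)\subset X^0$.*

*Proof.* Both $X$ and $X^0$ are closed. Take a test for $X$, with $\kappa'>\kappa$ as in (3). After translating, and adding constants and a quadratic, we may assume that $y_0=0$, that $m(0,t_0)=\vartheta(0,t_0)=0$, and that the local maximum is strict.

We prove (4) if $t_0>0$, and also if $t_0=0$ and $\overline D\cap X^0=\emptyset$. By Lemma 2.3, the second case gives $X(0)\subset X^0$.

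**Step 1: a global profile.** The set $K=\{x\in\overline D\cap X(t_0):\phi(x)=0\}$ is a nonempty compact subset of $D$. Choose an open set $D_0$ with $K\subset D_0\Subset D$, and put
$$\psi_0=\max\{\phi+\delta\operatorname{dist}(\cdot,D_0)-C'\operatorname{dist}(\cdot,D),\,-C\}.$$
Take $\delta>0$ small, then $C'$ large, then $C$ large. Then:

* $\psi_0=\phi$ in $D_0$, $\psi_0\ge\phi$ in $D$, and $\psi_0>\phi$ on $\partial D$;
* $\sup_{X(t_0)\setminus D_0}\psi_0<0$;
* $|\psi_0|\le C$, with strict inequality on $\overline D$, and $\psi_0=-C$ outside a compact set.

If the $X_n^\varepsilon$ are the complements, put
$$\Omega=\mathbb R^d,\qquad f=C+\psi_0,\qquad\psi=R_\lambda f-C,\qquad\psi_\varepsilon=w_\varepsilon^--C .$$
If $X_n^\varepsilon=E_n^\varepsilon$, let $\Omega$ be a cube containing $D$ and all the sets $E_n^\varepsilon-y$ with $|y|\le1$. Choose $f\in\mathcal L$ equal to $C-\psi_0$ on $\Omega$, and put
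$$\psi=C-R_\lambda f,\qquad\psi_\varepsilon=C-w_\varepsilon^+ .$$

In both cases let $H=(\psi-\psi_0)/\lambda$ on $\Omega$. Passing to the complement changes the sign of the depth. So the contact property takes the same form in both cases:

$(**)$ If $n\ge1$ and the maximum of $\psi_\varepsilon$ on $X_n^\varepsilon-y$ lies in $(-C,C)$, then some maximum point $x$ has $\operatorname{dep}_{X^\varepsilon_{n-1}}(x+y)\ge H(x)-o_\varepsilon$.

**Step 2: $H\ge\kappa'$ in $D_0$ for small $\lambda$.** We have $\psi\to\psi_0$ uniformly on $\Omega$ as $\lambda\to0$. So, for small $\lambda$, (7) holds in $D$, and $w=(\phi+\lambda\kappa'-\psi)^+1_D$ has compact support in $D$.

Apply (3) to $w$ and (7) to $-w$:
$$\kappa'\int w\ \le\ \int_{\{w>0\}}\big(\sigma(\nabla\psi)-\sigma(\nabla\phi)\big)\ \le\ \int Hw .$$
On $\{w>0\}$ we have $H\le(\psi-\phi)/\lambda<\kappa'$. Hence $w=0$. Since $\psi_0=\phi$ in $D_0$, the claim follows.

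**Step 3: a discrete contact point.** Let $\lambda=\lambda_\varepsilon\to0$ so slowly that $\psi_\varepsilon\to\psi_0$ uniformly on $\Omega$ and still $o_\varepsilon\to0$. Pass to a subsequence along which some point of $K\times\{t_0\}$ is a limit of points $(x_\varepsilon,n_\varepsilon\tau)$ with $x_\varepsilon\in X^\varepsilon_{n_\varepsilon}$.

Let $\mathcal N$ be a small compact neighbourhood of $(0,t_0)$. Consider $\psi_0(x)-\vartheta(y,t)$ for $(y,t)\in\mathcal N$ and $(x+y,t)\in X$. For $x\notin D_0$ it is bounded above by a negative constant, because $X$ is closed. For $x\in D_0$ it is at most $m-\vartheta$. So its maximum is $0$, attained exactly on $K\times\{(0,t_0)\}$.

Now maximize $\psi_\varepsilon(x)-\vartheta(y,n\tau)$ over $x,y\in\mathbb Z_\varepsilon$ and $n\ge0$, subject to $(y,n\tau)\in\mathcal N$ and $x+y\in X_n^\varepsilon$. Only finitely many values occur, and the maximum is at least $-o(1)$. Hence the maximizers are bounded and cluster only in $K\times\{(0,t_0)\}$.

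For small $\varepsilon$, all maximizers therefore have $x\in D_0$ and $n\ge1$. When $t_0=0$, the latter uses $K\cap X^0=\emptyset$. Fix $\kappa''\in(\kappa,\kappa')$. By $(**)$ and Step 2, some maximizer $(x,y,n)$ satisfies
$$\operatorname{dep}_{X^\varepsilon_{n-1}}(x+y)>\kappa''.\tag{9}$$

**Step 4: the velocity.** Put $q=-\nabla\vartheta(0,t_0)$. We claim that, along a subsequence, there are $\xi_\varepsilon\in\frac\varepsilon\tau\mathbb Z^d$ with
$$x+y+\tau\xi_\varepsilon\in X_{n-1}^\varepsilon,\qquad\xi_\varepsilon\to\xi,\qquad q\cdot\xi\ge G(q,\kappa).$$

If $\kappa\ge0$, let $\xi$ attain the maximum in (2), and approximate it by points $\xi_\varepsilon\in\frac\varepsilon\tau\mathbb Z^d$. Eventually $c(\xi_\varepsilon)<\kappa''$, so (9) gives the claim.

If $\kappa<0$, then (9) provides $\xi_\varepsilon$, possibly zero, with $c(\xi_\varepsilon)\le|\kappa|$ and $x+y+\tau\xi_\varepsilon\in X^\varepsilon_{n-1}$. Any cluster point $\xi$ lies in the symmetric set $\Lambda\cap\{c\le|\kappa|\}$, so $q\cdot\xi\ge G(q,\kappa)$.

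The triple $(x,y+\tau\xi_\varepsilon,n-1)$ is admissible in the maximization of Step 3. Hence
$$\vartheta(y,n\tau)\le\vartheta(y+\tau\xi_\varepsilon,(n-1)\tau).$$
Dividing the difference by $\tau$ and passing to the limit gives $\partial_t\vartheta+q\cdot\xi\le0$. This implies (4). ∎

## 6. Proofs of Theorems A and B

**Uniqueness.** Let $u,\tilde u$ be level-set solutions with the same initial datum. By Theorem 4.1, $\{u\ge s\}$ and $\{\tilde u\le s'\}$ are disjoint whenever $0<s'<s$. So $u\le\tilde u$, and by symmetry $u=\tilde u$.

**Existence.** Use the energies of Example 2. For each $s>0$, take discrete flows starting from $\{u_0\ge s\}\cap\mathbb Z_\varepsilon$. Let $E^s$ and $F^s$ be the subflows that Proposition 5.3 associates with these flows and with their complements. They cover $\mathbb R^d\times[0,\infty)$, and
$$E^s(0)\subset\{u_0\ge s\},\qquad F^s(0)\subset\{u_0\le s\}.$$

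By Theorem 4.1, $E^s\cap F^{s'}=\emptyset$ for $s'<s$. So $E^s$ decreases and $F^s$ increases with $s$. Also $E^s=\emptyset$ for $s>\max u_0$.

Define $u(x,t)=\sup(\{0\}\cup\{s:(x,t)\in E^s\})$. Then $u(\cdot,0)=u_0$, the function $u$ vanishes outside a fixed cube, and
$$\{u\ge s\}=\bigcap_{0<s'<s}E^{s'}\quad(s>0),\qquad\{u\le s\}=\bigcap_{s'>s}F^{s'}\quad(s\ge0).$$
These sets are closed, so $u$ is continuous. They are subflows by Lemma 2.4. This proves Theorem A.

**Convergence.** Let $E$ and $F$ be the limit sets of the given flows and of their complements. By Lemma 5.2 and Proposition 5.3, they are subflows with $E(0)\subset\{u_0\ge s\}$ and $F(0)\subset\{u_0\le s\}$.

By Theorem 4.1, $E$ avoids $\{u\le s'\}$ for $0<s'<s$, and $F$ avoids $\{u\ge s'\}$ for $s'>s$. So $E\subset\{u\ge s\}$ and $F\subset\{u\le s\}$. This is Theorem B. ∎

The convergence proof used only confinement to a cube and the contact property.

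**Proposition 6.1.** *(i) For fixed $c$ and $u_0$, the solution depends continuously on $(\sigma,\zeta)$, with respect to locally uniform convergence.*

*(ii) Let $\zeta=\infty$ and let $c$ be a norm, so that (2) reads $V=-c^\circ(\nu)\kappa_\sigma$. If $\sigma$ is smooth, then $u$ is the viscosity solution of [CGG]. If $\sigma$ is crystalline, then $u$ is the viscosity solution of [GP].*

*Proof.* (i) Let $(\sigma_j,\zeta_j)\to(\sigma,\zeta)$, with solutions $u_j$. Suppose $(x_j,t_j)\to(x,t)$ and $u_j(x_j,t_j)>s>0$. Run (1) with Example 2 for $\sigma_j$, starting from $\{u_0\ge s\}$.

By Theorem B we can choose $\varepsilon_j,\tau_j\to0$ with $\tau_j/\varepsilon_j\to\zeta$, such that the $j$-th flow at time $t_j$ contains a point within $1/j$ of $x_j$. This diagonal sequence of energies satisfies (P1)–(P3) for $\sigma$. So Theorem B gives $u(x,t)\ge s$. Likewise, $u_j(x_j,t_j)<s$ for all $j$ implies $u(x,t)\le s$.

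(ii) Let $\sigma$ be smooth and let $E$ be a subflow. Let $\Phi$ be smooth, with $\Phi\le0=\Phi(x_0,t_0)$ on $E$ near a point $(x_0,t_0)\in E$. Assume $t_0>0$ and $\nabla\Phi(x_0,t_0)\ne0$. On a small ball $D$ around $x_0$, put
$$\phi=\Phi(\cdot,t_0)-\delta|\cdot-x_0|^2,\qquad\vartheta(y,t)=\max_{x\in\overline D}\,[\phi(x)-\Phi(x+y,t)].$$
By the implicit function theorem, $\vartheta$ is smooth near $(0,t_0)$, and its first derivatives there are those of $-\Phi$ at $(x_0,t_0)$. This is a test. Letting $\delta$ and $D$ shrink gives
$$\partial_t\Phi\ge c^\circ(\nabla\Phi)\operatorname{div}\nabla\sigma(\nabla\Phi)\quad\text{at }(x_0,t_0).$$
This inequality, together with the absence of nucleation (Lemma 2.3), characterizes set-theoretic viscosity subsolutions [G, §5.1–5.2]. Applied to all superlevel and sublevel sets, it shows that $u$ is the viscosity solution.

Now let $\sigma$ be crystalline. By (i), $u$ is a locally uniform limit of viscosity solutions for smooth strictly convex norms $\sigma_j\to\sigma$. The stability theorem of [GP] states that such a limit is a viscosity solution in their sense. ∎

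## 7. The BEG model: proof of Theorem C

We must prove confinement and the contact property. The difficulty is that the term $|N(\omega)-N(\omega_{n-1})|$ is nonlocal and not submodular.

Put $\theta=1-k$ and $J(\omega)=\{\omega\ge0\}$. Let $M(\omega)$ be the number of bonds joining a $+1$ to a $-1$. For a set $Y$, let $b(Y)$ be the number of bonds leaving $Y$, and let $Y^+$ be $Y$ together with its neighbours. Checking each type of bond gives
$$\mathcal H_\mu:=\mathcal H+\mu N=\tfrac\theta2b(I)+\tfrac\theta2b(J)+\alpha(N+M)+(2-\theta-\alpha)M,\qquad\alpha=d\theta+\mu.\tag{10}$$
The assumption on $k$ lets us fix $\mu_0>0$ with $0<\alpha<2-\theta$ for $|\mu|\le3\mu_0$. We take $\varepsilon$ so small that $\mu_\varepsilon\le\mu_0$.

All four terms in (10) are submodular for the pointwise operations $\vee$ and $\wedge$. Indeed, $N=\#J-\#I$, and $M$ is a sum of terms $(1_I(x)-1_J(y))^+$. Moreover,
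$$N+M\ge\#(I^+\setminus I),\quad\text{with equality and }M=0\text{ if }J=I^+.\tag{11}$$

### 7.1 Confinement and surface tension

Let $\beta$ equal $1$ on a coordinate half-space, $0$ on the next lattice layer, and $-1$ beyond. Replacing $\omega$ by $\omega\wedge\beta$ does not increase $b(I)$, $b(J)$ or $M$.

It does not increase $N+M$ either. A new zero appears only at a site of the layer where $\omega=1$. The outward half-line from that site contains a zero or a $(+1,-1)$ bond of $\omega$, and this is removed.

So the cut does not increase $\mathcal H_\mu$ for $|\mu|\le\mu_0$. Taking $\mu=\pm\mu_\varepsilon$ gives
$$\mathcal H(\omega\wedge\beta)+\mu_\varepsilon|N(\omega\wedge\beta)-N(\omega)|\le\mathcal H(\omega).$$
Hence the minimizers in Theorem C exist, and $I(\omega_n)$ lies in every cube containing $I(\omega_0)$.

It also follows that
$$P^\mu_\varepsilon(E)=\varepsilon^{d-1}\min\{\mathcal H_\mu(\omega):I(\omega)=E\}$$
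is well defined and satisfies (P2). It satisfies (P1) because $\mathcal H_\mu$ is submodular.

**Lemma 7.1.** *The energies $P_\varepsilon^{\pm\mu_\varepsilon}$ satisfy (P3) with $\sigma=\theta(\|\cdot\|_1+d\|\cdot\|_\infty)$.*

For $d=2$ this is the surface tension found in [ACS].

*Proof.* Write $\mathrm{TV}(w)=\varepsilon^{d-1}\sum_{\text{bonds}}|w(x)-w(y)|$. Let $v_\varepsilon^+(x)$ be the maximum of $v_\varepsilon$ over $x$ and its neighbours. Then $v_\varepsilon^+=v_\varepsilon+\varepsilon\|\nabla v_\varepsilon\|_\infty+O(\varepsilon^2)$. Choosing $J=I^+$ at each level gives
$$\hat P_\varepsilon(v_\varepsilon)\le\tfrac\theta2\mathrm{TV}(v_\varepsilon)+\tfrac\theta2\mathrm{TV}(v_\varepsilon^+)+\alpha\varepsilon^{d-1}\sum(v_\varepsilon^+-v_\varepsilon)\ \longrightarrow\ \int\sigma(\nabla v).$$

For the lower bound, take an optimal configuration for each of the finitely many sets $\{v_\varepsilon>s\}$. Let $J_s$ be its set $J$, and put $\tilde v_\varepsilon=\int_0^\infty1_{J_s}\,ds$. By (10) and (11), the reverse inequality holds with $\mathrm{TV}(\tilde v_\varepsilon)$ in place of $\mathrm{TV}(v^+_\varepsilon)$.

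Moreover, $\varepsilon^d\sum|\tilde v_\varepsilon-v_\varepsilon|\le\varepsilon\hat P_\varepsilon(v_\varepsilon)/\alpha\to0$. Lower semicontinuity of the total variation gives $\liminf\mathrm{TV}(\tilde v_\varepsilon)\ge\int\|\nabla v\|_1$. ∎

### 7.2 One barrier for all chemical potentials

**Lemma 7.2.** *For each large integer $L$ there is a configuration $\beta$, with $I(\beta)\ne\emptyset$ and $J(\beta)\subset[-2L\varepsilon,2L\varepsilon]^d$, that has the following property. If $|\mu|\le\mu_0$, $\omega$ is a configuration, and $\omega'$ is either $\omega\vee\beta$ or $\omega\wedge(-\beta)$, then*
$$\mathcal H_\mu(\omega')\le\mathcal H_\mu(\omega)+\frac{4d}L\,\#\big(I(\omega)\triangle I(\omega')\big).\tag{12}$$

*Proof.* Take $\varepsilon=1$, $Q_L=\{0,\dots,L-1\}^d$ and $\rho=2d/L$. As in Petridis's argument [P], choose a nonempty $K\subset Q_L$ minimizing $\#(K^+\setminus K)/\#K$. Call the minimum $\rho_1$, so that $\rho_1\le\rho$. Let $\beta_K$ be the configuration with $I=K$ and $J=K^+$.

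By (11), the submodular functional $\mathcal G=N+M-\rho_1\#I$ is nonnegative on configurations below $\beta_K$, and it vanishes at $\beta_K$. Hence
$$\mathcal G(\omega\vee\beta_K)\le\mathcal G(\omega)+\mathcal G(\beta_K)-\mathcal G(\omega\wedge\beta_K)\le\mathcal G(\omega).$$
The same holds for $M$.

Counting coordinate lines shows that $b(Y)\ge\rho\#Y$ for $Y\subset Q_L$, with equality for $Y=Q_L$. By the same argument, $b(Y)-\rho\#Y$ does not increase when a translate of $Q_L$ is added to a finite set $Y$.

Put $\beta=\max_{q\in Q_L}\beta_K(\cdot-q)$. Both $I(\beta)$ and $J(\beta)$ are unions of translates of $Q_L$. So the map $\omega\mapsto\omega\vee\beta$ increases none of
$$b(I)-\rho\#I,\qquad b(J)-\rho\#J,\qquad\mathcal G,\qquad M .$$
Combine these with weights $\frac\theta2$, $\frac\theta2$, $\alpha'$ and $2-\theta-\alpha'$, where $\alpha'=\alpha+\theta\rho/2$. The weights are positive for $|\mu|\le2\mu_0$ and $L$ large. By (10), the combination equals $\mathcal H_\mu-(\theta\rho+\alpha'\rho_1)\#I$.

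Write $\Delta$ for the change under $\omega\mapsto\omega\vee\beta$. We have shown that $\Delta\mathcal H_\mu\le2\rho\,\Delta\#I$ for $|\mu|\le2\mu_0$. This is the first case of (12).

For $|\mu|\le\mu_0$ and $L$ large, it also gives
$$\Delta\mathcal H_\mu=\Delta\mathcal H_{\mu-2\rho}+2\rho\,\Delta N\le2\rho\,\Delta\#J .$$
This inequality involves only spins near $J(\beta)$, so it applies to $-\omega$. Since $\mathcal H_\mu$ is even and $J(-\omega)$ is the complement of $I(\omega)$, the second case follows. ∎

### 7.3 The contact property

Fix $f$ and $\lambda$, and assume $y=0$ by translation. Choose $L=L_\varepsilon\to\infty$ with $L\varepsilon\to0$ and $\mu_\varepsilon/(L\varepsilon)\to0$. Let $\beta$ be given by Lemma 7.2. All errors $o(1)$ below are uniform in $n$ and in the site. The case $I(\omega_{n-1})=\emptyset$ is trivial, and we write $\operatorname{dep}$ for $\operatorname{dep}_{I(\omega_{n-1})}$.

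**Proof of (C1).** Let $v_\varepsilon$ be given by Lemma 3.1 for $P=P_\varepsilon^{-\mu_\varepsilon}$, and put
$$w^+_\varepsilon(x)=\min_{z\in J(\beta)}v_\varepsilon(x-z).$$
This converges uniformly to $v$. Let $s>0$ be its minimum on $I(\omega_n)$. Put $T=\{w^+_\varepsilon>s\}$, and let $A=I(\omega_n)\setminus T$ be the set of minimum points.

Start from $T\cup A$ and, for each $z\in J(\beta)$ in turn, delete the points with $v_\varepsilon(x-z)=s$. Inequality (5) applies to each deletion, and the set left at the end is $T$. Therefore
$$P(T\cup A)-P(T)\ge\varepsilon^d\sum_A(h-o(1)).\tag{13}$$

Let $\beta_1=\min\{-\beta(\cdot-q):v_\varepsilon(q)\le s\}$. Then $I(\beta_1)=T$. For any configuration $\omega$, finitely many applications of Lemma 7.2 show that (12) holds for $\omega'=\omega\wedge\beta_1$.

In particular, if $\beta_0$ is optimal in the definition of $P(T)$, then so is $\beta_0\wedge\beta_1$. Choose an optimal $\beta_0\le\beta_1$. By submodularity, every configuration $\omega$ satisfies
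$$\varepsilon^{d-1}\big[\mathcal H_{-\mu_\varepsilon}(\omega)-\mathcal H_{-\mu_\varepsilon}(\omega\wedge\beta_0)\big]\ge P(I(\omega)\cup T)-P(T).\tag{14}$$

Our competitor is $\omega'=\omega_n\wedge\beta_0$, for which $I(\omega')=I(\omega_n)\setminus A$. Define the affine function
$$\Gamma(\mu)=\varepsilon^{-1}\big[\mathcal H_\mu(\omega_n)-\mathcal H_\mu(\omega')\big].$$
Minimality of $\omega_n$ and the triangle inequality give
$$\sum_A\operatorname{dep}\ \ge\ \min\{\Gamma(-\mu_\varepsilon),\Gamma(\mu_\varepsilon)\}.\tag{15}$$
By (13) and (14), $\Gamma(-\mu_\varepsilon)\ge\sum_A(h-o(1))$.

To estimate $\Gamma(\mu_\varepsilon)$, let $\omega''=\omega_n\wedge\beta_1$. Then $\omega''\ge\omega'$ and $I(\omega'')=I(\omega')$, so $N(\omega')\le N(\omega'')$. Applying (14) to $\omega''$ gives $\mathcal H_{-\mu_\varepsilon}(\omega')\le\mathcal H_{-\mu_\varepsilon}(\omega'')$. Hence $\mathcal H_{\mu_0}(\omega')\le\mathcal H_{\mu_0}(\omega'')$, and (12) yields
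$$\Gamma(\mu_0)\ge-\frac{4d}{L\varepsilon}\#A .$$

Put $t=2\mu_\varepsilon/(\mu_0+\mu_\varepsilon)$. Since $t/(L\varepsilon)\to0$ and $h$ is bounded,
$$\Gamma(\mu_\varepsilon)=(1-t)\Gamma(-\mu_\varepsilon)+t\,\Gamma(\mu_0)\ge\sum_A(h-o(1)).$$
Now (15) gives (C1).

**Proof of (C2).** Let $v_\varepsilon$ be given by Lemma 3.1 for $P=P_\varepsilon^{\mu_\varepsilon}$, and put $w^-_\varepsilon(x)=\max_{z\in I(\beta)}v_\varepsilon(x-z)$. Let $s>0$ be its maximum outside $I(\omega_n)$. Put $T=\{w^-_\varepsilon\ge s\}$, and let $A=T\setminus I(\omega_n)$ be the set of maximum points.

Start from $T\setminus A$, which contains $\{w_\varepsilon^->s\}$. For each $z\in I(\beta)$ in turn, add the missing points with $v_\varepsilon(x-z)=s$. By (6),
$$P(T)-P(T\setminus A)\le\varepsilon^d\sum_A(h+o(1)).$$

Let $\beta_1=\max\{\beta(\cdot-q):v_\varepsilon(q)\ge s\}$, so that $I(\beta_1)=T$. By (12), there is an optimal $\beta_0\ge\beta_1$ for $P(T)$. Submodularity gives, for every $\omega$,
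$$\varepsilon^{d-1}\big[\mathcal H_{\mu_\varepsilon}(\omega)-\mathcal H_{\mu_\varepsilon}(\omega\vee\beta_0)\big]\ge P(I(\omega)\cap T)-P(T).$$
Define $\Gamma$ as before, now with $\omega'=\omega_n\vee\beta_0$. Taking $\omega=\omega_n$ gives $\Gamma(\mu_\varepsilon)\ge-\sum_A(h+o(1))$.

Taking $\omega=\omega'':=\omega_n\vee\beta_1$ gives $\mathcal H_{\mu_\varepsilon}(\omega')\le\mathcal H_{\mu_\varepsilon}(\omega'')$. This time $N(\omega')\ge N(\omega'')$, so $\mathcal H_{-\mu_0}(\omega')\le\mathcal H_{-\mu_0}(\omega'')$. By (12), $\Gamma(-\mu_0)\ge-\frac{4d}{L\varepsilon}\#A$.

Interpolating as before, and using minimality of $\omega_n$,
$$-\sum_A\operatorname{dep}\ \ge\ \min\{\Gamma(-\mu_\varepsilon),\Gamma(\mu_\varepsilon)\}\ \ge\ -\sum_A(h+o(1)).$$
This gives (C2). Proposition 5.3 and the convergence argument of Section 6 now prove Theorem C. ∎
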